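# Small perturbation solutions of fully nonlinear equations under Hörmander's condition

Claude

*Autonomous unpublished manuscript*

**Abstract.** The small perturbation theorems of Savin and Y. Wang assume that the equation is uniformly elliptic or parabolic near a smooth solution. We replace this assumption by Hörmander's bracket condition. For arbitrary smooth Hörmander vector fields with drift, small viscosity solutions have Hölder continuous intrinsic second derivatives, and they are $C^\infty$ if the equation is. The operator need only be defined near the zero jet. In place of an Aleksandrov–Bakelman–Pucci estimate, the proof uses barriers with bounded second derivatives, obtained by dualizing a weak $(1,1)$ inequality.

## 1. Introduction

### 1.1. Known results

Savin [Sa] proved that a viscosity solution of an elliptic equation is $C^{2,\alpha}$ if it is uniformly close to a smooth solution. The operator need only be regular and uniformly elliptic near the jets of that solution. Y. Wang [Wa] proved the parabolic version, for
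$$G(D^2u,Du,u,x,t)-u_t=0. \tag{1.1}$$
Suppose that $G$ is elliptic and $G(0,0,0,\cdot)=0$. Suppose also that, near the zero jet, $G$ is uniformly elliptic and $C^1$ with bounded gradient, and $D_MG$ is uniformly continuous in $M$. Wang's theorem says that every sufficiently small viscosity solution is $C^{2,\alpha}$ in the interior.

Later work weakened the assumptions on the data.

- For uniformly elliptic or parabolic operators, Hölder and Dini data are treated in [dPT, dSdP, BSO].
- Lian–Zhang [LZ] and Fan [Fa] treat locally uniformly elliptic equations with Hölder data.
- Gutiérrez–Huang [GH] treat uniformly elliptic operators that are tangent at each matrix to a convex or concave operator.

All these results require ellipticity in every space direction, and they rely on Aleksandrov–Bakelman–Pucci (ABP) and Krylov–Safonov estimates. To my knowledge, such estimates are not available for general Hörmander vector fields.

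Harnack inequalities are known under Cordes–Landis conditions on Heisenberg and H-type groups [GT, Tr] and for Kolmogorov operators [AT]. For the kinetic equation they have recently been obtained without that restriction [HZ, LMM+]. These results concern particular vector fields, and they require ellipticity in the diffusive directions for all values of the second derivatives. Street's theory of fully nonlinear subelliptic equations [St] covers general vector fields, but starts from solutions that already have Hölder continuous second derivatives.

### 1.2. Setting

Let $\Omega\subset\mathbb R^n\times\mathbb R$ be open, with points $z=(x,t)$. Let $X_0,X_1,\dots,X_m$, $m\ge1$, be smooth real vector fields on $\Omega$ such that

**(H)** $X_0t=-1$, $X_it=0$ for $i\ge1$, and $X_0,\dots,X_m$ together with their iterated brackets span $\mathbb R^{n+1}$ at every point.

Give $X_0$ weight $2$ and the other fields weight $1$. We write $X^I$ for a product of these fields and $|I|$ for its total weight. A *control curve of size $r$* is an absolutely continuous $\gamma:[0,1]\to\Omega$ with $\dot\gamma=\sum c_iX_i$, where $|c_0|\le r^2$ and $|c_i|\le r$ for $i\geq1$. The infimum of the sizes of curves joining $z$ to $z'$ is the control distance $d(z,z')$. It induces the Euclidean topology.

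Let $\mathbb S=\mathrm{Sym}(m)\times\mathbb R$, with the product order and the Euclidean inner product. Put
$$Xu=(X_iu)_{i\ge1},\qquad X^2u=\tfrac12(X_iX_ju+X_jX_iu)_{i,j\ge1},$$
$$\mathcal Du=(X^2u,X_0u)\in\mathbb S,\qquad Ju=(\mathcal Du,Xu,u).$$
We study
$$F[u]:=F(\mathcal Du,Xu,u,z)=0. \tag{1.2}$$
The continuous function $F$ need only be defined on $\mathcal J_\delta\times O$, where $O\subset\Omega$ is open and
$$\mathcal J_\delta=\{(M,p,s)\in\mathbb S\times\mathbb R^m\times\mathbb R:\ |M|,|p|,|s|<\delta\}.$$

**Definition.** A function $u\in C(O)$ is a *solution* of (1.2) if the following hold whenever $\phi$ is smooth near $z\in O$ and $(M,X\phi(z),u(z))\in\mathcal J_\delta$.

- If $u-\phi$ has a local minimum at $z$ and $M\le\mathcal D\phi(z)$, then $F(M,X\phi(z),u(z),z)\le0$.
- If $u-\phi$ has a local maximum at $z$ and $M\ge\mathcal D\phi(z)$, then $F(M,X\phi(z),u(z),z)\ge0$.

If $F$ is defined for all jets and is nondecreasing in $M$, every continuous viscosity solution in the usual sense is a solution in this sense.

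Fix $0<\lambda\le\Lambda$ and $0<\alpha<1$, and let
$$\mathcal A=\{(A,b)\in\mathbb S:\ \lambda I\le A\le\Lambda I,\ \lambda\le b\le\Lambda\}.$$
Our hypotheses on $\mathcal J_\delta\times O$ are:

**(F1)** For each $(p,s,z)$ there is $a=a(p,s,z)\in\mathcal A$ such that $M\mapsto F(M,p,s,z)-\langle a,M\rangle$ is $\varepsilon_0$-Lipschitz.

**(F2)** $|F(M,p,s,z)-F(M,p',s',z')|\le\omega\big(|p-p'|+|s-s'|+d(z,z')\big)$.

Here $\omega\ge0$ is nondecreasing, $\omega(r)/r^\alpha$ is nonincreasing, and
$$\bar\omega(r):=\int_0^r\omega(s)\,\frac{ds}{s}<\infty.$$
Note that $\omega\le\bar\omega$. The main example is $\omega(r)=Cr^\alpha$. Every bounded Dini modulus $\omega_0$ is dominated by an admissible one, namely $\sup_{k\ge1}k^{-\alpha}\omega_0(kr)$, the supremum being over real $k$.

### 1.3. The main theorem

**Theorem 1.** *Assume (H), and let $K\subset\Omega$ be compact. There are positive constants $\varepsilon_0,R_0,c_0,C_0$, depending only on the vector fields, $\Omega$, $K$, $\lambda$, $\Lambda$ and $\alpha$, with the following property.*

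*Let $z_0\in K$, $0<R\le R_0$, $0<\delta\le1$ and $T\in\mathbb R\cup\{+\infty\}$. Put $Q_r=\{z:d(z,z_0)<r,\ t<T\}$. Let $F$ satisfy (F1) and (F2) on $\mathcal J_\delta\times Q_{2R}$, and let $u$ solve (1.2) in $Q_{2R}$. Suppose that*
$$\mathcal E:=R^{-2}\sup_{Q_{2R}}|u|+\sup_{Q_{2R}}|F(0,0,0,\cdot)|+\bar\omega(R)\le c_0\delta .$$

*(a) The derivatives $X^Iu$ with $|I|\le2$, taken along integral curves, exist and are continuous in $Q_R$, and (1.2) holds pointwise. For $z,z'\in Q_R$ and $d=d(z,z')$,*
$$|X^Iu(z)|\le C_0\mathcal ER^{2-|I|}\qquad(|I|\le2),$$
$$|X^Iu(z)-X^Iu(z')|\le C_0\big(\mathcal E\,(d/R)^\alpha+\bar\omega(d)\big)\qquad(|I|=2).$$

*(b) If $F$ is $C^\infty$, then $u\in C^\infty(Q_R)$.*

**Wang's theorem is a special case.** Take $X_i=\partial_{x_i}$, $X_0=-\partial_t$ and $T=0$, and write (1.1) as $G+X_0u=0$. Viscosity solutions are solutions in our sense, since a test function can be modified by a semidefinite quadratic form in $x$. Wang's hypotheses give (F1) after decreasing $\delta$, and (F2) with $\omega(r)=Cr^\alpha$. Choosing first $R$ and then $\sup|u|$ small makes $\mathcal E$ as small as we wish. A covering gives his estimates, including at the top of the cylinder by continuity.

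**What is new.** Uniform parabolicity is replaced by (H). There is no restriction on the step, no group structure is assumed, and the rank of $X_1,\dots,X_m$ may vary. Two examples are:

- Kinetic equations $u_t+v\cdot\nabla_xu=G(D_v^2u,\nabla_vu,u,x,v,t)$. Here $X_i=\partial_{v_i}$ and $X_0=-\partial_t-v\cdot\nabla_x$.
- Subelliptic equations $G(X^2u,Xu,u,x)=0$, where $X_1,\dots,X_m$ are bracket generating in $\mathbb R^n$. Here we take $X_0=-\partial_t$ and regard $u$ as a stationary solution of $G+X_0u=0$.

I know of no earlier theorem of this kind for either example, even on the Heisenberg group. In addition, $F$ may be nonlinear in $X_0u$ and merely Dini continuous in $(p,s,z)$. Differentiability in $M$ is replaced by the Cordes-type condition (F1). Section 7 gives applications.

A bracket condition is necessary for (b). If the brackets fail to span on an open set, Frobenius' theorem gives, on a smaller open set, a common first integral $g$ with $dg\ne0$. Every continuous function of $g$ then solves $\sum_{i\ge1}X_i^2u+X_0u=0$.

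We do not prove a Krylov–Safonov theorem for arbitrary ellipticity ratios. Nor does Theorem 1 contain the result of [GH], which uses the Evans–Krylov theorem.

**Method.** As in Landis' growth lemma [La], we compare a supersolution with a potential of the set $E$ where it is large. The potential of $\mathbf 1_E$ may have unbounded second derivatives, so it cannot be used in an equation known only near the zero jet. We replace $\mathbf 1_E$ by a density with at least half the mass whose potential has bounded second derivatives. The duality argument producing this density comes from the theory of removable singularities and analytic capacity (Uy [Uy], Davie–Øksendal [DØ]). The subsequent iteration follows the scheme of Caffarelli [Caf] and Savin.

## 2. Linear preliminaries

### 2.1. Lifting

Fix $\bar z\in\Omega$ and $\ell\ge3$ such that the brackets of weight at most $\ell$ span near $\bar z$. Let $\mathbb G$ be the simply connected group whose Lie algebra is freely generated by left-invariant fields $Y_0,\dots,Y_m$ of weights $2,1,\dots,1$, modulo brackets of weight greater than $\ell$. Choose a basis $(Y_\beta)$ of iterated brackets containing the generators, and let $|\beta|$ be the weight of $Y_\beta$.

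Use exponential coordinates $y=(y_\beta)$, with $y_0$ the coordinate of $Y_0$. The dilations are $r\cdot y=(r^{|\beta|}y_\beta)$, and the homogeneous dimension is $q=\sum|\beta|>2$. Define $\|y\|=r$ by $|r^{-1}\cdot y|=1$, and put $B_r=\{\|y\|<r\}$. Thus $B_1$ is the Euclidean unit ball.

The Rothschild–Stein lifting theorem gives fields
$$\widetilde X_i=X_i+\sum_jc_{ij}(z,h)\partial_{h_j}$$
on a neighbourhood $U$ of $\bar\xi=(\bar z,0)$ in $\mathbb R^{\dim\mathbb G}$, such that the brackets $\widetilde X_\beta$ corresponding to the $Y_\beta$ form a frame. Let $\pi(z,h)=z$. Define $\Theta_\xi(\eta)=y$ by $\eta=\exp(\sum y_\beta\widetilde X_\beta)\xi$, and put
$$\rho(\xi,\eta)=\|\Theta_\xi(\eta)\|,\qquad \Phi_{\xi,r}(y)=\Theta_\xi^{-1}(r\cdot y),\qquad B(\xi,r)=\Phi_{\xi,r}(B_1).$$

Fix $a=(A,b)\in\mathcal A$, and let
$$\mathcal L=\sum A_{ij}\widetilde X_i\widetilde X_j+b\widetilde X_0,\qquad L=\sum A_{ij}Y_iY_j+bY_0 .$$
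We use the following published results. After shrinking $U$, the first two hold uniformly for $\xi$ in compact subsets and small $r$.

**(L1)** The map $\Theta_\xi(\eta)=-\Theta_\eta(\xi)$ is smooth in both variables, and each $\Theta_\xi$ is a chart. The function $\rho$ is comparable to the control distance of the lifted fields.

**(L2)** The pullback $Z_\beta$ of $r^{|\beta|}\widetilde X_\beta$ by $\Phi_{\xi,r}$ satisfies $\|Z_\beta-Y_\beta\|_{C^k(B_2)}\le C_kr$ for every $k$.

**(L3)** For domains $V_1\Subset V_2\Subset U$ and $v\in C^\infty(U)$,
$$\|\widetilde{\mathcal D}v\|_{L^2(V_1)}\le C\big(\|\mathcal Lv\|_{L^2(V_2)}+\|v\|_{L^2(V_2)}\big).$$

**(L4)** There is a function $\Gamma$, smooth away from $0$ and homogeneous of degree $2-q$, such that $-L\Gamma$ is the Dirac mass at $0$. Thus for $g\in C_c^\infty(\mathbb G)$, the function $g*\Gamma(y)=\int\Gamma(\zeta^{-1}y)g(\zeta)\,d\zeta$ is smooth, vanishes at infinity, and satisfies $L(g*\Gamma)=-g$.

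**(L5)** Continuous viscosity solutions of $Lv=0$ are distributional solutions, and hence smooth.

Lifting and (L1)–(L3) are due to Rothschild–Stein [RS] and Nagel–Stein–Wainger [NSW]. For statements including the drift, see [BZ, Theorem 2.2 and §§3.1–3.2]. Statement (L2) is the approximation theorem in rescaled form. Statement (L4) is Folland's theorem [Fo], and (L5) combines Ishii [Is] and Hörmander [Hö].

We record three consequences. For measurable $\Sigma\subset B_1$ and $y,y'\in B_1$,
$$c|\xi-\eta|\le\rho(\xi,\eta)\le C|\xi-\eta|^{1/\ell},\qquad |\Phi_{\xi,r}(\Sigma)|\asymp r^q|\Sigma|, \tag{2.1}$$
$$\rho(\Phi_{\xi,r}y,\Phi_{\xi,r}y')\le Cr|y-y'|^{1/\ell}. \tag{2.2}$$
The first two follow from (L1). For the third it suffices to consider nearby $y,y'$. Then (L2) and the inverse function theorem give $y'=\exp(\sum c_\beta Z_\beta)y$ with $|c_\beta|\le C|y-y'|$.

**Lemma 2.** *If $u$ solves (1.2), then $u\circ\pi$ solves the same equation with $\widetilde X$ in place of $X$ and $\pi\xi$ in place of $z$.*

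*Proof.* Let $u\circ\pi-\phi$ have a local minimum at $\xi=(z,h)$, and let $M\le\widetilde{\mathcal D}\phi(\xi)$ be as in the definition. Then $\phi(z,\cdot)$ has a local maximum at $h$. For $e>0$ this maximum is nondegenerate for $\phi_e(z',h')=\phi(z',h')-e|h'-h|^2$. By the implicit function theorem,
$$\psi(z')=\max_{h'\text{ near }h}\phi_e(z',h')$$
is smooth near $z$. The function $u-\psi$ has a local minimum at $z$, and $\psi\circ\pi-\phi_e$ has one at $\xi$. Hence $X\psi(z)=\widetilde X\phi(\xi)$ and $\mathcal D\psi(z)\ge M-Ce(I,0)$. Apply the definition to $\psi$ and let $e\to0$. Maxima are treated symmetrically. ∎

Through Section 6 we work in the lifted space and drop the tildes and $\pi$ where no confusion can arise. Since $d(\pi\xi,\pi\eta)\le C\rho(\xi,\eta)$, condition (F2) holds with $C\rho$ in place of $d$.

Fix domains $\bar\xi\in V\Subset V_1\Subset V_2\Subset U$. Centres of balls will lie in a fixed compact subset of $V$, and radii will be small enough that the balls lie well inside $V$. In Sections 2–4, constants may depend on this chart and on $a$, but not on centres or radii.

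### 2.2. The model operator

By (H), all brackets annihilate $t$. Therefore
$$t(\Phi_{\xi,r}y)=t(\xi)-r^2y_0 .$$
The coordinate $y_0$ is a group homomorphism, with $Y_0y_0=1$ and $Y_iy_0=0$ for $i\ge1$. Define the past half-balls
$$B_r^-=B_r\cap\{y_0>0\},\qquad B^-(\xi,r)=\Phi_{\xi,r}(B_1^-)=B(\xi,r)\cap\{t<t(\xi)\}.$$

**Lemma 3.** *(i) $\Gamma\ge0$, and $\Gamma=0$ on $\{y_0>0\}$.*

*(ii) If $v$ is a continuous viscosity solution of $Lv=0$ in $B_1^-$ with $|v|\le1$, then $v|_{B^-_{1/2}}$ has a smooth extension to $B_{1/2}$ whose $C^k$ norms are bounded independently of $v$.*

*Proof.* Suppose that $v$ is smooth, vanishes at infinity, and satisfies $Lv\le0$ on $\{y_0>c\}$. Then $v\ge0$ there. Otherwise, for small $e>0$, the function $v+e/(y_0-c)$ would have a negative interior minimum, although $L$ applied to it is strictly negative.

For $g\in C_c^\infty$, this maximum principle shows that $g*\Gamma\ge0$ if $g\ge0$, and that $g*\Gamma=0$ on $\{y_0>c\}$ if $g=0$ there. This proves (i). It also gives $g=-(Lg)*\Gamma$.

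In (ii), $v$ is smooth by (L5). Fix $\chi\in C_c^\infty(B_1)$ equal to $1$ on $B_{3/4}$. Given $y\in B_{1/2}^-$, apply the last identity to $g(\zeta)=\chi(\zeta)\vartheta(\zeta_0)v(\zeta)$, where $\vartheta$ is smooth, vanishes below $y_0/4$, and equals $1$ above $y_0/2$. Since $\Gamma(\zeta^{-1}y)=0$ for $\zeta_0<y_0$,
$$v(y)=-\int_{B_1^-}\Gamma(\zeta^{-1}y)\Big(vL\chi+2\sum A_{ij}Y_i\chi\,Y_jv\Big)(\zeta)\,d\zeta .$$
The integrand is smooth and compactly supported in $B_1^-$. Integration by parts gives $v(y)=\int_{B_1^-}k(y,\zeta)v(\zeta)\,d\zeta$, with $k$ smooth on $\overline{B}_{1/2}\times\overline{B}_1$ and independent of $v$. This formula defines the extension. ∎

Let $\mathcal P_N$ be the space of polynomials on $\mathbb G$ of weighted degree at most $N$, with norm $\|P\|_\infty=\sup_{B_1}|P|$. Let $\Pi_Ng$ be the part of the Taylor series of $g$ at $0$ of weighted degree at most $N$. For $0<\sigma\le1$,
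$$\big\|y\mapsto(g-\Pi_Ng)(\sigma\cdot y)\big\|_{C^{N+1}(B_1)}\le C\sigma^{N+1}\|g\|_{C^{N+1}(B_1)}, \tag{2.3}$$
with $C$ depending on $N$. Indeed, the bound holds for the remainder of the Euclidean Taylor expansion of degree $N$, and for each monomial of weighted degree greater than $N$.

By homogeneity, $\Pi_NL=L\Pi_{N+2}$. Hence $L:\mathcal P_{N+2}\to\mathcal P_N$ has the linear right inverse $\mathcal RP=-\Pi_{N+2}((\chi P)*\Gamma)$, with $\chi$ as above.

## 3. Potentials with bounded second derivatives

Fix a smooth $\chi_0:\mathbb G\to[0,1]$ that vanishes near $0$ and equals $1$ outside $B_{1/2}$. For $e>0$ put $\Gamma_e(y)=\Gamma(y)\chi_0(e^{-1}\cdot y)$. For small $e$ define
$$k_e(\xi,\eta)=\Gamma_e(\Theta_\eta(\xi)),\qquad \mathcal U_ef(\xi)=\int_Vk_e(\xi,\eta)f(\eta)\,d\eta .$$
The kernel is smooth and nonnegative. With derivatives in $\xi\in V_2$ and $\rho=\rho(\xi,\eta)$, we have, uniformly in $e$,
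$$|X^Ik_e|\le C_I\rho^{2-q-|I|},\qquad |\mathcal Lk_e|\le C\rho^{1-q}+Ce^{-q}\mathbf 1_{\{\rho<e\}} . \tag{3.1}$$
Only small $\rho$ needs checking. Use $k_e(\Phi_{\eta,\rho}y,\eta)=\rho^{2-q}\Gamma_{e/\rho}(y)$. Near $\|y\|=1$, the functions $\Gamma_s$, $s>0$, are bounded in every $C^k$, and $L\Gamma_s=0$ there unless $1<s<C$. Now (L2) gives (3.1).

**Proposition 4.** *There is a constant $C$ with the following property. Let $E,W\subset V$ be compact, with $|E|>0$, and let $e>0$ be small. Then there is a measurable $f$ such that*
$$0\le f\le\mathbf 1_E,\qquad \int f\ge\tfrac12|E|,\qquad |\mathcal D\,\mathcal U_ef|\le C\ \text{ on }W .$$

*Proof.* Put $\mathcal S=\mathcal D\,\mathcal U_e$. Its adjoint acts on $\mathbb S$-valued functions or measures by
$$\mathcal S^*\nu(\eta)=\int\langle\mathcal Dk_e(\xi,\eta),d\nu(\xi)\rangle .$$

*Step 1: a weak type estimate.* By (3.1) and Schur's test, $\mathcal U_e$ and $\mathcal L\,\mathcal U_e$ are bounded from $L^2(V)$ to $L^2(V_2)$, uniformly in $e$. By (L3), $\mathcal S:L^2(V)\to L^2(V_1;\mathbb S)$ and its adjoint are uniformly bounded. Integrating (3.1) along control curves gives
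$$|\mathcal Dk_e(\xi,\eta)-\mathcal Dk_e(\xi',\eta)|\le C\frac{\rho(\xi,\xi')}{\rho(\xi,\eta)^{q+1}}\qquad\text{if }\rho(\xi,\eta)\ge C\rho(\xi,\xi'). \tag{3.2}$$
We claim that for $g\in L^1(V;\mathbb S)$ and $s>0$,
$$|\{\eta\in V:|\mathcal S^*g|>s\}|\le C_1\|g\|_1/s, \tag{3.3}$$
with $C_1$ independent of $e$.

If $s$ is at most a fixed multiple of $\|g\|_1$, this follows from $|V|<\infty$. For larger $s$, the Calderón–Zygmund decomposition at height $s$ (see [CW]) involves only small balls in $V_1$, where (2.1) gives the doubling property. It yields $g=g_0+\sum_{j\ge1}g_j$, where each $g_j$, $j\ge1$, has mean zero and is supported in a ball $D_j$, and
$$\|g_0\|_2^2\le Cs\|g\|_1,\qquad \sum\|g_j\|_1\le C\|g\|_1,\qquad\sum|D_j|\le C\|g\|_1/s .$$
The $L^2$ bound controls $\mathcal S^*g_0$. By (3.2), the integral of $|\mathcal S^*g_j|$ outside a fixed dilate of $D_j$ is at most $C\|g_j\|_1$. Chebyshev's inequality gives (3.3).

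The kernel is continuous, so mollification and Fatou's lemma extend (3.3) to measures with compact support in $V$.

*Step 2: duality.* Let $\mathcal C$ be the convex set of $f$ with $0\le f\le\mathbf 1_E$ and $\int f\ge|E|/2$. Suppose that $\mathcal S\mathcal C$ misses the open ball of radius $3C_1$ about $0$ in $C(W;\mathbb S)$. By the Hahn–Banach theorem there is an $\mathbb S$-valued measure $\nu$ on $W$, of total variation $1$, such that
$$\int f\,\mathcal S^*\nu\ge3C_1\qquad\text{for all }f\in\mathcal C .$$
By (3.3), the indicator function of $E\cap\{|\mathcal S^*\nu|\le2C_1/|E|\}$ belongs to $\mathcal C$. For this function the integral is at most $2C_1$, a contradiction. ∎

## 4. Approximate solutions

Call a continuous function $w$ on an open set an *$(\varepsilon,r)$-solution* if the following holds for both signs. Whenever $\phi$ is smooth, $\pm w-\phi$ has a local minimum at $\eta$, and
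$$M\le r^2\mathcal D\phi(\eta),\qquad |M|\le1/\varepsilon,\qquad r|X\phi(\eta)|\le1/\varepsilon, \tag{4.1}$$
we have $\langle a,M\rangle\le\varepsilon$.

The condition becomes weaker as $\varepsilon$ increases. If $w$ is an $(\varepsilon,r)$-solution and $\theta,\kappa>0$, then $\pm(w-\text{const})/\kappa$ is a $(C(\theta,\kappa)\varepsilon,\theta r)$-solution.

**Lemma 5 (decay of oscillation).** *There are $\varepsilon_1,\theta,c_1\in(0,1)$ with the following property. If $r\le\varepsilon_1$ and $w$ is an $(\varepsilon_1,r)$-solution in $B^-(\xi,r)$ with $0\le w\le1$, then*
$$\operatorname*{osc}_{B^-(\xi,\theta r)}w\le1-c_1 .$$

*Proof.* The function $\Gamma$ is homogeneous and not identically zero. By Lemma 3(i), there is a compact set $\Sigma\subset B_1^-\setminus B_{1/2}$ of positive measure on which $\Gamma(-y)\ge c>0$.

Let $\varrho=\gamma r$, with $\gamma$ small and to be fixed below. Replacing $w$ by $1-w$ if necessary, we may assume that the compact set
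$$E=\Phi_{\xi,\varrho}(\Sigma)\cap\{w\ge\tfrac12\}$$
has at least half the measure of $\Phi_{\xi,\varrho}(\Sigma)$. Thus $|E|\asymp\varrho^q$. By continuity, choose $e<\varrho$ so that $w>1/4$ within $\rho$-distance $e$ of $E$.

Take $f$ from Proposition 4 with $W=\overline{B(\xi,r)}$, and put $\psi=\varrho^{-2}\mathcal U_ef$. Since $\int_E\rho(\cdot,\eta)^{j-q}d\eta\le C\varrho^j$ for $j=1,2$, estimate (3.1) and Proposition 4 give
$$0\le\psi\le C,\qquad \varrho|X\psi|+\varrho^2|\mathcal D\psi|\le C\qquad\text{on }W, \tag{4.2}$$
$$|\mathcal L\psi|\le C/\varrho\qquad\text{on }B^-(\xi,r)\cap\{w\le\tfrac14\}. \tag{4.3}$$
These constants do not depend on $e$ or $\gamma$.

For $\eta\in E$ we have $k_e(\xi,\eta)=\Gamma(-\Theta_\xi\eta)\ge c\varrho^{2-q}$. Hence $\psi(\xi)\ge4c_2$, with $c_2>0$ independent of $\gamma$. On $W\setminus B(\xi,r/2)$, (3.1) gives $\psi\le C\gamma^{q-2}$. Fix $\gamma$ so that this is at most $c_2$. Integrating (4.2) along control curves, fix $\theta$ so that $\psi\ge3c_2$ on $B(\xi,\theta r)$.

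Let $\tau=t(\xi)-t$. Then $0<\tau<r^2$ on $B^-(\xi,r)$, while $X\tau=0$ and $\mathcal D\tau=(0,1)$. Define
$$\phi=c_3\big(\psi-2c_2+c_2\tau/r^2\big),$$
with a fixed $c_3>0$ so small that $\phi\le1/4$. Within $B^-(\xi,r)$, we have $\phi\le0$ outside $B(\xi,r/2)$ and $\phi\ge c_2c_3$ on $B^-(\xi,\theta r)$. For $\varepsilon_1$ small, (4.2) and (4.3) give $r|X\phi|+r^2|\mathcal D\phi|\le1/\varepsilon_1$ and
$$r^2\mathcal L\phi\ge c_3(c_2\lambda-Cr/\gamma)>\varepsilon_1\qquad\text{where }w\le\tfrac14 . \tag{4.4}$$

Suppose that $w<\phi$ somewhere. For small $s>0$, the function $w-(\phi-s/\tau)$ takes a negative value. It is negative only in $B(\xi,r/2)\cap\{\tau\ge4s\}$, so it attains its minimum at an interior point $\eta$, and $w(\eta)<1/4$. We have
$$X(\phi-s/\tau)=X\phi,\qquad \mathcal D(\phi-s/\tau)=\mathcal D\phi+(0,s/\tau^2)\ge\mathcal D\phi .$$
So $M=r^2\mathcal D\phi(\eta)$ satisfies (4.1) for the test function $\phi-s/\tau$. This gives $r^2\mathcal L\phi(\eta)\le\varepsilon_1$, contradicting (4.4). Therefore $w\ge\phi\ge c_2c_3=:c_1$ on $B^-(\xi,\theta r)$. ∎

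**Lemma 6 (improvement of flatness).** *For each integer $N\ge0$ there is a constant $\widehat C_N$ with the following property. For every $\sigma\in(0,1)$ there is $\varepsilon\in(0,1)$ such that, if $r\le\varepsilon$ and $w$ is an $(\varepsilon,r)$-solution in $B^-(\xi,r)$ with $|w|\le1$, then some $H\in\mathcal P_{N+2}$ satisfies*
$$LH=0,\qquad\|H\|_\infty\le\widehat C_N,\qquad|w\circ\Phi_{\xi,r}-H|\le\widehat C_N\sigma^{N+3}\ \text{ on }B_\sigma^- .$$

*Proof.* By (L1), fix $c_*>0$ such that $B^-(\eta,c_*r)\subset B^-(\xi,r)$ whenever $\eta\in B^-(\xi,c_*r)$. If $\sigma\ge c_*/2$, we can take $H=0$. So let $\sigma<c_*/2$.

Consider any sequence of $(\varepsilon_k,r_k)$-solutions $w_k$ in $B^-(\xi_k,r_k)$, with $|w_k|\le1$ and $r_k\le\varepsilon_k\to0$. For fixed $j$ and all large $k$, we can apply Lemma 5 $j$ times. This gives
$$\operatorname*{osc}_{B^-(\eta,\theta^jc_*r_k)}w_k\le2(1-c_1)^j\qquad\text{for all }\eta\in B^-(\xi_k,c_*r_k).$$
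If $t(\eta')\le t(\eta)$ and $\rho(\eta,\eta')<\theta^jc_*r_k$, both $\eta$ and $\eta'$ lie in the closure of this half-ball. By (2.2), the functions $w_k\circ\Phi_{\xi_k,r_k}$ are therefore asymptotically uniformly equicontinuous on $B_{c_*}^-$. A subsequence converges uniformly there to a continuous function $v$.

Any fixed smooth test function, transported by $\Phi_{\xi_k,r_k}$, satisfies (4.1) for large $k$ with $M=r_k^2\mathcal D\phi$. By (L2) and the persistence of strict extrema under uniform convergence, $Lv=0$ in the viscosity sense.

By Lemma 3(ii), rescaled, $v|_{B^-_{c_*/2}}$ extends smoothly to $B_{c_*/2}$ with fixed bounds. Let $H=\Pi_{N+2}v$. Since $Lv$ vanishes on a half-ball, $LH=\Pi_NLv=0$. By (2.3), $\|H\|_\infty\le C$ and $|v-H|\le C\sigma^{N+3}$ on $B_\sigma^-$, with $C$ independent of $\sigma$ and of the sequence.

Thus, with $\widehat C_N\ge C+1$, the conclusion holds for all large $k$ in the subsequence. There is consequently no sequence of counterexamples. ∎

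## 5. Proof of Theorem 1(a)

We may assume that $\mathcal E>0$ and $R_0\le1$. Cover $K$ by the projections of finitely many of the charts above. For small $R_0$, the set $Q_{2R}\times\{0\}$ lies well inside a fixed open set $V_0\Subset V$ in one of them. Call $\xi\in V_0$ *admissible* if $\pi\xi\in Q_{3R/2}$. For a fixed $c\in(0,1)$, the lifted equation holds in $B^-(\xi,cR)$ for every admissible $\xi$.

**Step 1: freezing the operator.** For each $a\in\mathcal A$, apply Lemma 6 with $N=0$. Choose $\sigma\le1/2$ with
$$(\widehat C_0+1)\sigma^3\le\sigma^{2+\alpha},$$
and let $\varepsilon$ be the corresponding constant. By (L2) there is $C'$ such that $r^2|\mathcal D(P\circ\Phi_{\xi,r}^{-1})(\xi)|\le C'$ for all $P\in\mathcal P_2$ with $\|P\|_\infty\le\widehat C_0+1$. Choose $e_a>0$ with
$$10e_a\le\varepsilon^2,\qquad 10C'e_a\le\lambda\sigma,\qquad 2e_a\le\lambda .$$
Cover $\mathcal A$ by finitely many balls with centres $a$ and radii $e_a$. Let $\varepsilon_0$ be the least of these radii over all the charts. Only finitely many operators are now involved, so all constants below are uniform.

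Fix an admissible $\xi$, and a centre $a=(A,b)$ with $|a(0,0,\xi)-a|<e_a$. Let $|p|,|s|<\min(R,\delta)$. Compare $F(M,p,s,\xi)-F(0,p,s,\xi)$ with the same difference at $p=0$, $s=0$, for $|M|=\delta/2$. By (F1) and (F2),
$$|a(p,s,\xi)-a(0,0,\xi)|\le2\varepsilon_0+4\omega(2R)/\delta\le2\varepsilon_0+8c_0\le3\varepsilon_0$$
for $c_0$ small. Hence, for such $p$ and $s$,
$$M\mapsto F(M,p,s,\xi)-\langle a,M\rangle\quad\text{is }5e_a\text{-Lipschitz}. \tag{5.1}$$

**Step 2: iteration.** Put
$$r_k=cR\sigma^k,\qquad\kappa_k=C_*\big(\mathcal E\sigma^{k\alpha}+\omega(r_k)\big),\qquad\Psi(r)=\mathcal E(r/R)^\alpha+\bar\omega(r).$$
We shall choose $C_*$ large, then $R_0$ small, and finally $c_0$ small. During the induction, constants $C$ do not depend on these choices. The assumptions on $\omega$ give
$$\sigma^\alpha\kappa_k\le\kappa_{k+1}\le\kappa_k,\qquad\sum_{j\ge k}\kappa_j\le CC_*\Psi(r_k)\le CC_*\mathcal E . \tag{5.2}$$

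We construct $v_0=0$ and
$$v_{k+1}=v_k+\kappa_kr_k^2\,P_k\circ\Phi_{\xi,r_k}^{-1},\qquad P_k\in\mathcal P_2,\quad\|P_k\|_\infty\le\widehat C_0+1, \tag{5.3}$$
such that
$$|u-v_k|\le\kappa_kr_k^2\ \text{ in }B^-(\xi,r_k),\qquad|F[v_k](\xi)|\le\kappa_k/C_* . \tag{5.4}$$
For $k=0$ this holds if $C_*\ge c^{-2}$.

Suppose that $v_k$ has been constructed. By (5.2) and (5.3), it is a polynomial in $\Theta_\xi$ whose coefficients of weighted degree $j$ are at most $CC_*\mathcal ER^{2-j}$. Therefore
$$|Jv_k-Jv_k(\xi)|\le CC_*\mathcal Er_k\le CR\kappa_k\qquad\text{on }B(\xi,r_k). \tag{5.5}$$
Every jet used below has size at most $CC_*\mathcal E/\varepsilon$. For $c_0$ small, all these jets lie in $\mathcal J_{\delta/2}$, and (5.1) applies at $(p,s)=(Xv_k(\xi),v_k(\xi))$.

We claim that $w=(u-v_k)/(\kappa_kr_k^2)$ is an $(\varepsilon,r_k)$-solution in $B^-(\xi,r_k)$. Let $w-\phi$ have a local minimum at $\eta$, and assume (4.1) with $r=r_k$. Testing the equation with $v_k+\kappa_kr_k^2\phi$ gives
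$$F\big(\mathcal Dv_k(\eta)+\kappa_kM,\ Xv_k(\eta)+\kappa_kr_k^2X\phi(\eta),\ u(\eta),\ \eta\big)\le0 .$$
For $c_0$ small, the last three arguments are within $Cr_k$ of $(Xv_k(\xi),v_k(\xi),\xi)$. Replacing them by these values costs at most $C\omega(r_k)\le C\kappa_k/C_*$. By (5.1), (5.4) and (5.5),
$$\langle a,M\rangle\le C/C_*+CR_0+5e_a/\varepsilon\le\varepsilon$$
for $C_*$ large and $R_0$ small. The argument for $-w$ is the same, which proves the claim.

Let $H$ be given by Lemma 6. In (5.3) take $P_k=H+\mu y_0$, with $|\mu|\le\sigma$ to be chosen. On $B^-(\xi,r_{k+1})$,
$$|u-v_{k+1}|\le\kappa_kr_k^2(\widehat C_0+1)\sigma^3\le\kappa_{k+1}r_{k+1}^2 .$$
By (L2), $\mathcal Dv_{k+1}(\xi)=\mathcal Dv_k(\xi)+\kappa_kM_\mu$, where $|M_\mu|\le C'$ and $|\langle a,M_\mu\rangle-b\mu|\le Cr_k$. The lower order part of the jet changes by at most $C\kappa_kr_k\le r_k$. Hence
$$\big|\kappa_k^{-1}F[v_{k+1}](\xi)-b\mu\big|\le C/C_*+CR_0+5C'e_a<\lambda\sigma .$$
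By the intermediate value theorem, some $\mu\in[-\sigma,\sigma]$ gives $F[v_{k+1}](\xi)=0$. This completes the induction.

From now on $C_*$ is absorbed in $C$. For $j\ge k$ we have $|v_{j+1}-v_j|\le C\kappa_jr_k^2$ on $B(\xi,r_k)$. By (5.2), the $v_k$ converge to a polynomial $v_\xi$ in $\Theta_\xi$, of weighted degree at most $2$, with
$$|u-v_\xi|\le Cr^2\Psi(r)\quad\text{in }B^-(\xi,r),\qquad0<r\le cR. \tag{5.6}$$
Moreover $F[v_\xi](\xi)=0$, each $C^k(V)$ norm of $v_\xi$ is at most $C_k\mathcal E$, and $|X^Iv_\xi(\xi)|\le C\mathcal ER^{2-|I|}$ for $|I|\le2$.

**Step 3: derivatives.** For $|I|\le2$ put $u_I(\xi)=X^Iv_\xi(\xi)$. By (5.6), $u_\emptyset=u$.

Let $\xi,\eta$ be admissible, with $r=\rho(\xi,\eta)$ at most a small fixed multiple of $R$. Let $\zeta$ be whichever of the two has the smaller time coordinate. Then
$$B^-(\zeta,r)\subset B^-(\xi,Cr)\cap B^-(\eta,Cr).$$
By (5.6), the function $g=(v_\xi-v_\eta)\circ\Phi_{\zeta,r}$ is bounded by $Cr^2\Psi(r)$ on $B_1^-$. Applying (2.3) from a fixed scale gives
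$$\|g-\Pi_2g\|_{C^3(B_1)}\le C\mathcal Er^3\le Cr^2\Psi(r).$$
All norms on $\mathcal P_2$ are equivalent, so $\|g\|_{C^2(\overline B_1)}\le Cr^2\Psi(r)$. By (L2),
$$|u_I(\eta)-X^Iv_\xi(\eta)|\le Cr^{2-|I|}\Psi(r),\qquad|I|\le2. \tag{5.7}$$
Thus the $u_I$ are continuous, and $|u_I(\eta)-u_I(\xi)|\le C\Psi(r)$ for $|I|=2$.

Along $\eta=\exp(sX_i)\xi$ we have $r=|s|$ if $i\ge1$, and $r=|s|^{1/2}$ if $i=0$. Since $\Psi(0+)=0$, (5.7) shows that $X_iu_I(\xi)$ exists and equals $X_iX^Iv_\xi(\xi)$ whenever $X_iX^I$ has weight at most $2$. Hence $u_I=X^Iu$.

Finally we return to $\Omega$. Lifted integral curves project to the original ones, so these derivatives are the lifts of the corresponding derivatives of the original $u$. This gives their existence, their bounds and the pointwise equation.

Let $z,z'\in Q_R$, with $d(z,z')$ at most a small fixed multiple of $R$. Lift a control curve of size $2d(z,z')$ joining them, starting at $\xi=(z,0)$. It ends at an admissible point $\eta$ over $z'$, with $\rho(\xi,\eta)\le Cd(z,z')$. This gives the stated modulus of continuity. For larger distances that estimate follows from $|X^Iu|\le C\mathcal E$. ∎

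## 6. Proof of Theorem 1(b)

Fix $\xi_0=(z,0)$ with $z\in Q_R$, and an integer $N\ge1$. Constants may now depend on $F,u,\xi_0,N$. Put $a=D_MF(Ju(\xi_0),\xi_0)$. By (F1), $a$ is within $\varepsilon_0\le\lambda/2$ of $\mathcal A$. So Sections 2–4 apply to $a$, with ellipticity constants $\lambda/2$ and $2\Lambda$.

Choose $\sigma$ so that $(\widehat C_N+1)\sigma^{1/2}\le1$ and $C\sigma^{1/2}\le1/2$, where $C$ is the constant in (2.3). Take $\varepsilon$ from Lemma 6. Choose $\varepsilon'\in(0,\varepsilon/2]$ so that
$$\|g\|_{C^{N+1}(B_1)}\le\varepsilon'\quad\Longrightarrow\quad\|\mathcal R\Pi_Ng\|_\infty\le\sigma^{N+3}.$$
For small $r$ and $\xi\in B(\xi_0,r)$, put
$$r_k=r\sigma^k,\qquad\kappa_k=(r+\Psi(r))^{1/2}\sigma^{k(N+1/2)},\qquad\Phi_k=\Phi_{\xi,r_k}.$$
Below, $o(1)$ denotes a quantity that tends to zero as $r\to0$, uniformly in $k$ and $\xi$. Since $t(\xi_0)<T$, the full ball $B(\xi,r)$ projects into $Q_{2R}$ for small $r$.

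Starting from $v_0=v_\xi$, we construct
$$v_{k+1}=v_k+\kappa_kr_k^2P_k\circ\Phi_k^{-1},\qquad P_k\in\mathcal P_{N+2},\quad\|P_k\|_\infty\le\widehat C_N+1,$$
such that, with $g_k=\kappa_k^{-1}F[v_k]\circ\Phi_k$,
$$|u-v_k|\le\kappa_kr_k^2\ \text{ in }B^-(\xi,r_k),\qquad\|g_k\|_{C^{N+1}(B_1)}\le\varepsilon' . \tag{6.1}$$
For $k=0$ and small $r$, the first bound follows from (5.6). The second holds because $F[v_\xi](\xi)=0$, so that $\|g_0\|_{C^{N+1}}\le Cr/\kappa_0=o(1)$.

Suppose that $v_k$ has been constructed. The polynomial $(v_k-v_0)\circ\Phi_0$ has norm at most
$$C\sum_{j<k}\kappa_jr_j^2\sigma^{-j(N+2)}\le C\kappa_0r^2 . \tag{6.2}$$
By (L2), $J(v_k-v_0)\circ\Phi_0=O(\kappa_0)$ in $C^{N+1}(B_1)$. Composing with the dilation by $\sigma^k$ and using the continuity of $Ju$, we get
$$(Jv_k\circ\Phi_k,\ \Phi_k)=(Ju(\xi_0),\xi_0)+o(1)\qquad\text{in }C^{N+1}(B_1). \tag{6.3}$$

Let $w=(u-v_k)/(\kappa_kr_k^2)$. Suppose that $w-\phi$ has a local minimum at $\eta\in B^-(\xi,r_k)$ and that (4.1) holds at scale $r_k$. The equation, the mean value theorem and (6.3) give
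$$0\ge\kappa_k^{-1}F\big(Jv_k+\kappa_k(M,r_k^2X\phi,r_k^2w),\eta\big)\ge-\varepsilon'+\langle a,M\rangle-o(1).$$
The same argument applies to $-w$. So $w$ is an $(\varepsilon,r_k)$-solution for small $r$.

Take $H$ from Lemma 6, and set $P_k=H-\mathcal R\Pi_Ng_k$. The first bound in (6.1) for $k+1$ follows from $(\widehat C_N+1)\sigma^{N+3}\le\sigma^{N+5/2}$.

For the second bound, let $Z$ denote the rescaled fields in (L2), and $\mathcal D_Z$ the corresponding version of $\mathcal D$. Then
$$J(v_{k+1}-v_k)\circ\Phi_k=\kappa_k\big(\mathcal D_ZP_k,\ r_kZP_k,\ r_k^2P_k\big).$$
The integral form of the mean value theorem, (6.3) and (L2) give, in $C^{N+1}(B_1)$,
$$\kappa_k^{-1}F[v_{k+1}]\circ\Phi_k=g_k+LP_k+o(1)=g_k-\Pi_Ng_k+o(1).$$
By (2.3),
$$\|g_{k+1}\|_{C^{N+1}(B_1)}\le\sigma^{-N-1/2}\big(C\sigma^{N+1}\varepsilon'+o(1)\big)\le\varepsilon' .$$
This completes the induction for one fixed small $r$, independent of $k$ and $\xi$.

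For $j\ge k$ we have $|v_{j+1}-v_j|\le C\kappa_kr_k^2\sigma^{(j-k)/2}$ on $B(\xi,r_k)$. Hence the $v_k$ converge to a polynomial $v_\infty$ in $\Theta_\xi$, with coefficients bounded uniformly in $\xi$ by (6.2), and
$$|u-v_\infty|\le C\rho(\xi,\cdot)^{N+5/2}\qquad\text{in }B^-(\xi,r).$$

Given an integer $j\geq1$, take $N=\ell(j+1)$. By (2.1), the Euclidean Taylor polynomial of $v_\infty$ of degree $j$ at $\xi$ approximates $u(\eta)$ within $C|\eta-\xi|^{j+1}$, for $\eta$ near $\xi$ with $t(\eta)<t(\xi)$.

Every open Euclidean ball lies in $\{t<t(\xi)\}$, where $\xi$ is the point of its boundary with the largest time. So on each small ball near $\xi_0$, of radius $s$, the function $u$ is within $Cs^{j+1}$ of a polynomial of degree at most $j$. Campanato's characterization of Hölder spaces [Cam] gives $u\in C^j$ near $\xi_0$. Since $j$ and $z$ are arbitrary, the original $u$ is smooth in $Q_R$. ∎

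## 7. Applications

The first application is a criterion for smoothness that involves a single point.

**Corollary 7.** *Assume (H). Let $F$ be defined for all jets, continuous, and nondecreasing in $M$. Let $u$ be a continuous viscosity solution of (1.2). Suppose that $u-\varphi=o(d(\cdot,z_0)^2)$ at $z_0$ for some smooth $\varphi$. Then $F[\varphi](z_0)=0$.*

*If moreover $F$ is smooth near $(J\varphi(z_0),z_0)$, and $D_MF=(A,b)$ at that point satisfies $A>0$ and $b>0$, then $u$ is $C^\infty$ near $z_0$.*

*Proof.* Lift the equation by Lemma 2, and let $\xi=(z_0,0)$. For fixed $e>0$ and small $r$, the function $u-\varphi+er^2|\Phi_{\xi,r}^{-1}|^2$ has an interior minimum in $B(\xi,r)$. The jet tested there is within $Ce+o(1)$ of $J\varphi(z_0)$. Letting $r\to0$ and then $e\to0$ gives $F[\varphi](z_0)\le0$. The opposite inequality is symmetric.

Now consider $u-\varphi$ and the operator $F(J\varphi(z)+\cdot,z)$. For small $\delta$ and $z$ near $z_0$, it satisfies (F1) with $a=(A,b)$, and (F2) with $\omega(r)=Cr^\alpha$. Since $\mathcal E\to0$ as $R\to0$, Theorem 1(b) applies. ∎

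In the next two statements, $X_1,\dots,X_m$ is a basis of the first layer of a Carnot group. A function is h-convex if it is convex along horizontal segments. Put $\det^+M=\det M$ for $M\ge0$, and $\det^+M=0$ otherwise. This function is continuous and nondecreasing.

**Corollary 8 (horizontal Monge–Ampère equation).** *In an open subset of a Carnot group of step two, let $f>0$ be smooth, and let $u$ be a continuous h-convex viscosity solution of $\det^+X^2u=f$. Then $u$ is $C^\infty$ outside a relatively closed set of measure zero.*

*Proof.* The Aleksandrov theorem for h-convex functions in step two [DGNT, Ma] states that at almost every $x_0$ there is a polynomial $\varphi$ with $u-\varphi=o(d(\cdot,x_0)^2)$. Regard $u$ as a stationary solution, as in §1.3. By Corollary 7, $\det^+X^2\varphi(x_0)=f(x_0)>0$. So $X^2\varphi(x_0)$ is positive definite. Near this matrix, $\det^+$ is smooth with positive definite derivative. The second part of Corollary 7 shows that $u$ is smooth near $x_0$. ∎

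**Corollary 9 (quasilinear equations).** *In a Carnot group of any step, let $u$ be a continuous viscosity solution of $\operatorname{tr}(A(Xu)X^2u)=0$. Suppose that $u$ is Pansu differentiable at $x_0$, with horizontal gradient $p_0$, and that $A$ is smooth and positive definite near $p_0$. Then $u$ is $C^\infty$ near $x_0$.*

*Proof.* The functions $u_r(x)=r^{-1}\big(u(x_0(r\cdot x))-u(x_0)\big)$ solve the same equation. They converge locally uniformly to a smooth $\varphi$ with $X\varphi=p_0$ and $X^2\varphi=0$. Apply Theorem 1 to the stationary solution $u_r-\varphi$, choosing first $\delta$, then $R$, and then $r$ small. ∎

This applies to the horizontal $p$-Laplace equation, $1<p<\infty$, whenever $p_0\ne0$.
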